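\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Bcy}{B^{\mathrm{cyc}}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Integrality of traces in group rings via the norm diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
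This paper uses the diagonal of the smash power to show that a prime
dividing the denominator of the trace of an idempotent matrix over a
complex group ring is the order of an element of the group. This proves
a conjecture of Farkas for all groups, and it implies Kaplansky's
idempotent conjecture in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

In any ring, the map $x\mapsto x^p$ is additive modulo $p$ and
commutators. The reason is equivariant: the cyclic group $C_p$ freely
permutes the mixed terms of $(x+y)^{\otimes p}$. For spectra, this
observation becomes a diagonal equivalence
\[
X\simeq \Phi^{C_p}(X^{\wedge p}),
\]
and reduction modulo $p$ is no longer involved. B\"okstedt's smash
product and the Hill--Hopkins--Ravenel norm \cite{HHR} are two models of
the smash power with this property; Angeltveit, Blumberg, Gerhardt, Hill
and Lawson showed that they agree \cite{ABGHL}. The diagonal gives
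topological Hochschild homology its cyclotomic structure, which
B\"okstedt, Hsiang and Madsen used to study the $K$-theory of group
rings \cite{BHM}.

We apply this structure to an old problem about $K_0$ of group rings.
Let $G$ be a discrete group and $k$ a field of characteristic zero. For
a square matrix $e=(e_{ij})$ over $k[G]$, let $e(g)$ be the coefficient
of $g$ in $\sum_i e_{ii}$, and put $\tr(e)=e(1)$. Kaplansky proved that
an idempotent $e\in\bC[G]$ other than $0$ and $1$ has $0<\tr(e)<1$
\cite{Kaplansky}. Zalesskii proved that the trace of an idempotent is
rational \cite{Zalesskii}. Farkas conjectured that a prime can divide its
denominator only if $G$ has an element of that order \cite{Farkas}; see
\cite{BV} for an account of all three statements.

Farkas's conjecture is known for groups satisfying the Baum--Connes
conjecture \cite{Lueck} or the Farrell--Jones conjecture \cite{BLR}. The
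methods that apply to every group go back to Zalesskii, Formanek
\cite{Formanek} and Bass \cite{Bass}. They reduce $e$ modulo $p$ and take
$p$th powers. Berrick and Hesselholt refined this argument using the
fixed points of $\THH$ \cite{BH}. But $e$ can be reduced modulo $p$ only
when its entries are $p$-integral, and then so is its trace. Our purpose
is to supply a Frobenius argument at the remaining primes.

\begin{definition}
For a set $\Sigma$ of primes, let $G_\Sigma\subset G$ consist of the
elements whose order is finite and has all its prime factors in
$\Sigma$. Put
\[
\tr_\Sigma(e)=\sum_{g\in G_\Sigma}e(g).
\]
In particular $\tr_\emptyset=\tr$.
\end{definition}

Our main result contains Farkas's conjecture as the case
$\Sigma=\emptyset$.

\begin{theorem}\label{thm:main}
Let $G$ be any group, $k$ a field of characteristic zero, and $e$ an
idempotent matrix over $k[G]$. Then $\tr_\Sigma(e)$ is rational. If a
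prime $p$ divides its denominator, then $p\notin\Sigma$ and $G$ has an
element of order $p$.
\end{theorem}

For finite $G$ and $e=|G|^{-1}\sum g$, this is Frobenius's theorem that
the $\Sigma$-part of $|G|$ divides $|G_\Sigma|$. For torsion-free $G$, it
says that $\tr(e)$ is an integer, and so gives Kaplansky's idempotent
conjecture in characteristic zero.

\begin{corollary}\label{cor:kaplansky}
If $G$ is torsion-free and $k$ is a field of characteristic zero, then
the only idempotents of $k[G]$ are $0$ and $1$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement at one prime, which
allows infinite support. Let $\bC_p\langle G\rangle$ be the Banach
algebra of functions $G\to\bC_p$ tending to zero, under convolution.
Regard $W(\overline{\bF}_p)$ as a subring of $\bC_p$, and write $\sigma$
for its Frobenius.

\begin{theorem}\label{thm:padic}
Let $G$ be any group, and let $\chi\colon G\to W(\overline{\bF}_p)$ be a
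class function with $\chi(g^p)=\sigma(\chi(g))$ for all $g$. For every
idempotent matrix $e$ over $\bC_p\langle G\rangle$,
\[
\sum_{g\in G}\chi(g)\,e(g)\in\bZ_p .
\]
In particular, $\tr(e)\in\bZ_p$ if $G$ has no element of order $p$.
\end{theorem}

We obtain no bound on the power of $p$ in the denominator when $G$ has
$p$-torsion. Nor do we prove Bass's conjecture, that $\sum_{x\sim g}e(x)$
vanishes for $g$ of infinite order. That conjecture also implies
Corollary~\ref{cor:kaplansky}. We have an unconfirmed recollection that a
proof of it was announced by OpenAI in 2026, and so we claim no priority
for the corollary. Bass's conjecture makes no assertion about the
denominators at elements of finite order, or about
$\bC_p\langle G\rangle$.

To describe the proof, let $\cO$ be the ring of integers of $\bC_p$, let
$T=\THH(\cO)$, and let $\bT$ be the circle group. The function $\chi$
defines a map $\tau\colon\THH(R)\to T$ that commutes with Frobenius,
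where $R$ is a matrix ring over the completion of $\cO[G]$. The
idempotent $e$ need not lie in $R$, but $\pi e$ does for some power $\pi$
of $p$. We record the relation $(\pi e)^2=\pi\cdot\pi e$ in a commutative
monoid $\Pi$, and study the diagram of $\bT$-spaces
\begin{equation}\label{eq:main}
\xymatrix@C=1.6em{
& Z_w\ar[d]^{q}\ar[r] & \Bcy\Pi\ar[r]
& \Omega^\infty\THH(R)\ar[r]^-{\tau} & \Omega^\infty T.\\
S(V_j)\ar[r]^-{g_j} & X_w
}
\end{equation}
Here $w=4p^j$, the space $Z_w$ is the part of the cyclic bar construction
lying over $\pi^we$, and $X_w$ is the space of nonempty subsets of the
circle with at most $w$ points. The space $S(V_j)$ is the unit sphere of
a representation. The argument has three steps:
\begin{enumerate}
\item showing that $q$ is a mod $p$ homology isomorphism and
constructing $g_j$, so that \eqref{eq:main} defines a $T$-cohomology
class on $S(V_j)$ (Section~\ref{sec:spaces});
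\item showing that these classes, untwisted by the $j$th power of
Frobenius, converge to a Frobenius eigenvector in Fontaine's ring
$A_{\mathrm{inf}}$ (Section~\ref{sec:limit}); and
\item constructing $\tau$ and passing from $\bC_p$ to $k$
(Section~\ref{sec:groups}).
\end{enumerate}

Several of the ideas come from elsewhere. The limit in the second step is
modelled on the perfection of prismatic cohomology of Bhatt and Scholze
\cite{BS}. That cyclotomic invariants of a ring can see its generic fibre
was suggested by the theorem of Bhatt, Clausen and Mathew on
$K(1)$-local $K$-theory \cite{BCM}, and by the refined topological
Hochschild homology of Efimov and Scholze. Comparing pieces of a cyclic
bar construction with representation spheres is a method of Hesselholt
and Madsen \cite{HM}.

\section{A brief review of the cyclotomic Frobenius}

\subsection{Basic definitions}\label{sec:basic}

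Fix a prime $p$. We identify $\bT/C_p$ with $\bT$ by the $p$th power map.
Thus the $C_p$-fixed points of a $\bT$-space form a $\bT$-space again,
and likewise for the Tate construction $(-)^{tC_p}$ of a spectrum with
$\bT$-action. Let $\bC(m)$ be the character $z\mapsto z^m$. All
equivariant spectra are Borel equivariant, and $\THH$ is always
$p$-completed.

We use the description of the cyclotomic structure in \cite{NS}. For an
associative ring spectrum $R$, the diagonal of the smash power induces a
natural $\bT$-equivariant map
\[
\varphi\colon\THH(R)\longrightarrow\THH(R)^{tC_p},
\]
whose target is $p$-complete when $R$ is connective. As a functor to
$p$-complete cyclotomic spectra, $\THH$ is symmetric monoidal
\cite[\S IV.2]{NS}, and it inverts mod $p$ equivalences. By Morita
invariance \cite{BM}, there is an equivalence of cyclotomic spectra
$\THH(M_n(\bS))\simeq\THH(\bS)$ inducing the matrix trace on $\pi_0$.

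\subsection{The cyclic bar construction}\label{sec:bar}

For a discrete monoid $M$, let $\Bcy M$ be the realization of its cyclic
bar construction. Edgewise subdivision gives an equivariant homeomorphism
\[
\Delta\colon\Bcy M\longrightarrow(\Bcy M)^{C_p}.
\]
The spectrum $\THH(\bS[M])$ is the $p$-completion of
$\Sigma^\infty_+\Bcy M$. Its Frobenius is induced by $\Delta$, followed
by the maps from fixed points to homotopy fixed points to the Tate
construction \cite[Lemma IV.3.1]{NS}.

If $M=G$ is a group, the components of $\Bcy G$ correspond to conjugacy
classes, and $\Delta$ carries the component of $g$ into that of $g^p$.

If $M$ is commutative, the $r$-simplices are the functions
$S^1_r\to M$. Here $S^1_\bullet$ is the cyclic set with
$S^1_r=\{0,\dots,r\}$ and realization $\bT$, and the structure maps
multiply along fibres. So a point of $\Bcy M$ is a finite configuration
on $\bT$ with labels in $M$; labels multiply when points collide, and
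points labelled $1$ are deleted. The map $\Delta$ pulls a configuration
back along the $p$-fold cover of $\bT$. The product of all the labels
decomposes $\Bcy M$ into subspaces $\Bcy(M;x)$, for $x\in M$.

\subsection{Perfectoid coefficients}

Let $\cO^\flat\subset\bC_p^\flat$ be the tilts of $\cO\subset\bC_p$, and
put $A=A_{\mathrm{inf}}=W(\cO^\flat)$. Write $\varphi$ also for the Witt
vector Frobenius, an automorphism of $A$. Fontaine's map
$\theta\colon A\to\cO$ is surjective, with kernel generated by an element
$\xi$. The ring $A$ is complete and separated for the $(p,\xi)$-adic
topology, and $\varphi$ and $\theta$ are continuous. There is a
Frobenius-equivariant map $W(\overline{\bF}_p)\to A$ whose composite with
$\theta$ is the inclusion in $\cO$.

The following is the only calculation of $\THH$ that we use. Recall that
$T=\THH(\cO)$, and that $(T^{tC_p})^{h\bT}\simeq T^{t\bT}$ by
\cite[Lemma II.4.2]{NS}.

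\begin{theorem}[{\cite[Theorem 6.1, Propositions 6.2 and 6.3]{BMS}}]
\label{thm:BMS}
There are isomorphisms
\[
\pi_*T\cong\cO[u],\qquad \pi_*T^{h\bT}\cong A[u,v]/(uv-\xi),
\qquad |u|=2,\quad |v|=-2,
\]
under which $\pi_0T^{h\bT}\to\pi_0T$ is $\theta$. The canonical map
$T^{h\bT}\to(T^{tC_p})^{h\bT}$ is an isomorphism on $\pi_0$. With this
identification, $\varphi^{h\bT}$ induces the Witt vector Frobenius on
$\pi_0$, and $\pi_*(T^{tC_p})^{h\bT}=A[\varphi(u)^{\pm1}]$.
\end{theorem}

For a $\bT$-space $Z$, define $A$-algebras
\[
h(Z)=\pi_0F(Z_+,T)^{h\bT},\qquad h'(Z)=\pi_0F(Z_+,T^{tC_p})^{h\bT}.
\]
Since $T$ and $T^{tC_p}$ are $p$-complete, both functors invert
equivariant maps that are isomorphisms on mod $p$ homology. There are two
natural ring maps
\[
\varphi\colon h(Z)\longrightarrow h'(Z),\qquad
\can\colon h(Z)\longrightarrow h'(Z^{C_p}).
\]
The first is induced by the Frobenius of $T$. For the second, restrict a
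class to $Z^{C_p}$, regard it as a $\bT/C_p$-equivariant map to
$T^{hC_p}$, and compose with $T^{hC_p}\to T^{tC_p}$. When $Z$ is a point,
these are the Frobenius and the identity of $A$.

An equivariant map $\THH(\bS[M])\to T$ up to homotopy is the same as a
class $y\in h(\Bcy M)$. By Section~\ref{sec:bar}, the map commutes with
Frobenius up to equivariant homotopy if and only if
\begin{equation}\label{eq:frob}
\varphi(y)=\Delta^*\can(y)\quad\text{in }h'(\Bcy M).
\end{equation}

\begin{lemma}\label{lem:euler}
For each finite-dimensional complex representation $V$ of $\bT$ there is
an element $E_V\in A$ such that the unit maps induce isomorphisms
\[
A/E_V\cong h(S(V)),\qquad A/\varphi(E_V)\cong h'(S(V)).
\]
Up to units, $E_{V\oplus V'}=E_VE_{V'}$. Moreover $\varphi^i(\xi)$
divides $E_{\bC(p^i)}$ for every $i\geq0$.
\end{lemma}

\begin{proof}
Let $d=\dim_\bC V$. The underlying $T$-module of $F(S^V,T)$ is
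$\Sigma^{-2d}T$. Its homotopy is even, so its homotopy fixed point
spectral sequence collapses. A generator therefore lifts to an
equivariant Thom class, which gives an equivariant equivalence of
$T$-modules $\Sigma^{-2d}T\simeq F(S^V,T)$. Let
$a_V\in\pi_{-2d}T^{h\bT}$ be the restriction of the Thom class to $S^0$.
The cofibre sequence $S(V)_+\to S^0\to S^V$ gives an exact sequence
\[
\pi_{2d}T^{h\bT}\xrightarrow{\ a_V\ }A\longrightarrow h(S(V))
\longrightarrow\pi_{2d-1}T^{h\bT}=0 .
\]
Since $\pi_{2d}T^{h\bT}=Au^d$, we may take $E_V=a_Vu^d$. Products of Thom
classes are Thom classes, so $E_V$ is multiplicative up to units. The
equivariant ring map $\varphi$ carries the Thom class to a Thom class for
$T^{tC_p}$, and $\varphi(u)^d$ generates $\pi_{2d}(T^{tC_p})^{h\bT}$. The
same exact sequence thus computes $h'(S(V))$.

We have $S(\bC(1))=\bT$ and $h(\bT)=\pi_0T$, so $E_{\bC(1)}$ generates
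$\ker\theta=(\xi)$. For $i\geq1$, the $\bT$-space $S(\bC(p^i))^{C_p}$ is
$S(\bC(p^{i-1}))$. Hence $\can$ is an $A$-algebra map
\[
A/E_{\bC(p^i)}\longrightarrow A/\varphi(E_{\bC(p^{i-1})}).
\]
So $\varphi(E_{\bC(p^{i-1})})$ divides $E_{\bC(p^i)}$, and the last claim
follows by induction.
\end{proof}

\begin{definition}\label{def:functional}
Let $R$ be a $p$-torsion-free associative $\cO$-algebra. A
\emph{cyclotomic functional} on $R$ is a $\bT$-equivariant map
$\tau\colon\THH(R)\to T$ that commutes, up to equivariant homotopy, with
Frobenius and with the action of $T$. It induces an $\cO$-linear map
$R\to\pi_0\THH(R)\to\cO$. We write $\tau_0\colon R[1/p]\to\bC_p$ for the
linear extension of this map.
\end{definition}

\section{Changing spaces}\label{sec:spaces}

In this section we fix $R$ and $\tau$ as in
Definition~\ref{def:functional}, and an idempotent $e\in R[1/p]$. We
construct the maps in \eqref{eq:main}.

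Choose a power $\pi$ of $p$ with $\pi e\in R$. Let $N=\bN[1/p]$, and
choose compatible roots $\pi^a\in\cO$ for $a\in N$. Write $N$
multiplicatively as $\{s^a\}$, and define
\[
\Pi=\{s^a: a\in N\}\sqcup\{s^a\epsilon: a\in N,\ a\geq1\},
\qquad \epsilon^2=\epsilon .
\]
This is a commutative monoid. It maps to the multiplicative monoid of $R$
by $s^a\mapsto\pi^a$ and $s^a\epsilon\mapsto\pi^ae$. For $a\in N$ and
integers $w\geq1$, put
\[
Y_a=\Bcy(N;s^a),\qquad Z_w=\Bcy(\Pi;s^w\epsilon).
\]

Let $X_w$ be the space of nonempty subsets of $\bT$ with at most $w$
points, with the rotation action. It is the realization of the cyclic set
whose $r$-simplices are the nonempty subsets of $S^1_r$ with at most $w$
elements. Taking preimages under the $p$-fold cover gives an equivariant
homeomorphism $\Delta\colon X_w\to X_{pw}^{C_p}$.

In a configuration belonging to $Z_w$, at least one and at most $w$ of
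the labels involve $\epsilon$. Recording their positions defines a map of
cyclic sets, and so an equivariant map
\[
q\colon Z_w\longrightarrow X_w .
\]
The map $\Delta$ carries $Z_w$ into $Z_{pw}^{C_p}$, and
$q\Delta=\Delta q$.

\begin{lemma}\label{lem:homology}
The maps $Y_a\to *$ and $q\colon Z_w\to X_w$ are isomorphisms on mod $p$
homology.
\end{lemma}

\begin{proof}
The ring $P=\bF_p[N]$ is the union of the polynomial rings
$\bF_p[s^{1/p^i}]$. The transition maps vanish on $1$-forms, so
$\HH(P/\bF_p)\simeq P$. The summand of $\HH(P/\bF_p)$ indexed by $s^a$ is
the chain complex of $Y_a$. This proves the first claim.

Put $f=s\epsilon$ and $B=\bF_p[\Pi]=P[f]/(f^2-sf)$. By the previous
paragraph, the map
\[
\HH(B/\bF_p)\longrightarrow
\HH(B/\bF_p)\otimes^{L}_{\HH(P/\bF_p)}P\simeq\HH(B/P)
\]
is an equivalence. Since $B$ is free over $P$ on $1$ and $f$, this is the
quotient map from the cyclic bar complex over $\bF_p$ to the cyclic bar
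complex over $P$. Both complexes split according to the product of the
entries in $\Pi$. The summand of the source indexed by $s^w\epsilon$ is
the chain complex of $Z_w$.

The corresponding summand of the target has a basis in degree $r$
consisting of the elements $s^{w-|I|}f_I$. Here $I\subset S^1_r$ satisfies
$1\leq|I|\leq w$, and $f_I$ is the tensor with $f$ in the positions $I$
and $1$ elsewhere. Because $f^2=sf$, each structure map replaces $I$ by
its image. So this summand is the chain complex of $X_w$, and the
quotient map is the one induced by $q$.
\end{proof}

\begin{proposition}\label{prop:classes}
There are a Teichm\"uller representative $\omega\in A$ with
$\theta(\omega)=\pi$, and classes $y_w\in h(X_w)$ for $w\geq1$, with the
following properties.
\begin{enumerate}
\item The value of $y_w$ in $\pi_0T=\cO$ at any point of $X_w$ is
$\pi^w\tau_0(e)$.
\item For each integer $a\geq0$, the restriction of $y_{w+a}$ to $X_w$ is
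$\omega^ay_w$.
\item $\varphi(y_w)=\Delta^*\can(y_{pw})$ in $h'(X_w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ring map $\bS[N]\to\cO$ gives a map $\THH(\bS[N])\to T$, and hence
classes $\omega_a\in h(Y_a)$. By Lemma~\ref{lem:homology}, $h(Y_a)=A$.
The map is multiplicative, so $\omega_{a+b}=\omega_a\omega_b$. Evaluating
at the vertex $s^a$ gives $\theta(\omega_a)=\pi^a$. The element
$\omega=\omega_1$ is a $p^i$th power for every $i$, and is therefore a
Teichm\"uller representative.

The composite $\THH(\bS[\Pi])\to\THH(R)\to T$ gives a class
$y\in h(\Bcy\Pi)$. By Lemma~\ref{lem:homology}, there is a unique $y_w$
with $q^*y_w=y|_{Z_w}$. The value of $y$ at the vertex $s^w\epsilon$ is
$\tau_0(\pi^we)$. Since $X_w$ has a single vertex, it is connected, and
(1) follows.

For (2), consider the square of ring spectra
\[
\xymatrix@R=1.5em{
\bS[N]\wedge\bS[\Pi]\ar[r]\ar[d] & \bS[\Pi]\ar[d]\\
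\cO\wedge R\ar[r] & R,
}
\]
whose horizontal maps are multiplications. It commutes because it does so
on $\pi_0$ and $R$ is discrete. Apply $\THH$, and use the compatibility
of $\tau$ with the action of $T$. We find that superposition of
configurations
\[
Y_a\times Z_w\longrightarrow Z_{w+a}
\]
pulls $y$ back to the external product of $\omega_a$ and $y|_{Z_w}$.
Superposition covers the inclusion $X_w\subset X_{w+a}$. The projection
$Y_a\times Z_w\to X_w$ is a mod $p$ homology isomorphism, so (2) follows.

Finally, $\tau$ commutes with Frobenius, so $y$ satisfies
\eqref{eq:frob}. Restricting to $Z_w$ and using $q\Delta=\Delta q$, we
see that the two sides of (3) agree after applying $q^*$. This map is an
isomorphism on $h'$.
\end{proof}

We now replace the spaces $X_w$ by spheres. For $j\geq0$, let
\[
V_j=\bigoplus_{i=0}^{j}\bC(p^i)^{\oplus p^{j-i}} .
\]
Then $V_j\subset V_{j+1}$, and $V_{j+1}^{C_p}\cong V_j$ under the
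identification $\bT/C_p\cong\bT$.

\begin{lemma}\label{lem:spheres}
If $w\geq4p^j$, there is exactly one equivariant homotopy class of
equivariant maps $S(V_j)\to X_w$.
\end{lemma}

\begin{proof}
The smooth $\bT$-manifold $S(V_j)$ is a finite $\bT$-CW complex
\cite{Illman}, with cells $\bT/C_{p^i}\times D^r$ for $0\leq i\leq j$.
Such a cell lies in the unit sphere of $V_j^{C_{p^i}}$, and
\[
\dim_\bC V_j^{C_{p^i}}=1+p+\dots+p^{j-i}\leq 2p^{j-i}-1 .
\]
Hence $r\leq4p^{j-i}-4$. The space $X_w^{C_{p^i}}$ is homeomorphic to
$X_{\lfloor w/p^i\rfloor}$, which is $(4p^{j-i}-2)$-connected by
Lemma~\ref{lem:connectivity}. So both maps and homotopies extend over
every cell.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

We keep the notation of Section~\ref{sec:spaces}. Choose equivariant maps
$g_j\colon S(V_j)\to X_{4p^j}$, and write $E_j=E_{V_j}$. Choose
$x_j\in A$ representing the class
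\[
g_j^*(y_{4p^j})\in h(S(V_j))=A/E_j .
\]

\begin{proposition}\label{prop:congruences}
We have $\theta(x_0)=\pi^4\tau_0(e)$, and for all $j\geq0$,
\begin{align}
x_{j+1}&\equiv\varphi(x_j) &&\bmod \varphi(E_j),\label{eq:congF}\\
x_{j+1}&\equiv\omega^{4(p-1)p^j}x_j &&\bmod E_j .\label{eq:congR}
\end{align}
\end{proposition}

\begin{proof}
Since $S(V_0)=\bT$, the first claim is
Proposition~\ref{prop:classes}(1). Put $w=4p^j$.

On $C_p$-fixed points, $g_{j+1}$ induces a map
$S(V_j)\to X_{pw}^{C_p}$. By Lemma~\ref{lem:spheres}, this map is
equivariantly homotopic to $\Delta g_j$. So
Proposition~\ref{prop:classes}(3) gives
\[
\can(g_{j+1}^*y_{pw})=g_j^*\Delta^*\can(y_{pw})=\varphi(g_j^*y_w)
\]
in $h'(S(V_j))=A/\varphi(E_j)$. The map $\can$ is a map of $A$-algebras,
and $\varphi$ is semilinear over the Frobenius of $A$. This proves
\eqref{eq:congF}.

By Lemma~\ref{lem:spheres} again, the restriction of $g_{j+1}$ to
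$S(V_j)\subset S(V_{j+1})$ is equivariantly homotopic to $g_j$ followed
by $X_w\subset X_{pw}$. Now \eqref{eq:congR} follows from
Proposition~\ref{prop:classes}(2) with $a=(p-1)w$.
\end{proof}

The multiplicities in $V_j$ were chosen to make the next estimate hold.

\begin{lemma}\label{lem:small}
The element $D_j=\varphi^{-j}(E_j)$ lies in $(\xi)$ and in
$(p,\xi)^{j+1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:euler}, $E_j$ is divisible by
$\prod_{i=0}^j\varphi^i(\xi)^{p^{j-i}}$. So $D_j$ is divisible by
\[
\prod_{r=0}^{j}\varphi^{-r}(\xi)^{p^r}.
\]
The factor with $r=0$ is $\xi$, and each of the $j+1$ factors is
congruent to $\xi$ modulo $p$.
\end{proof}

\begin{theorem}\label{thm:functional}
Let $\tau$ be a cyclotomic functional on a $p$-torsion-free associative
$\cO$-algebra $R$. Then $\tau_0(e)\in\bZ_p$ for every idempotent
$e\in R[1/p]$.
\end{theorem}

\begin{proof}
Put $z_j=\varphi^{-j}(x_j)$. Applying $\varphi^{-j-1}$ to
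\eqref{eq:congF} gives
\[
z_{j+1}\equiv z_j\mod D_j .
\]
By Lemma~\ref{lem:small}, the $z_j$ converge $(p,\xi)$-adically to an
element $z\in A$, and $\theta(z_j)$ is independent of $j$. Therefore
\[
\theta(z)=\theta(x_0)=\pi^4\tau_0(e).
\]

Since $\omega$ is a Teichm\"uller representative,
$\varphi(\omega)=\omega^p$. Applying $\varphi^{-j}$ to \eqref{eq:congR}
thus gives
\[
\varphi(z_{j+1})\equiv\omega^{4(p-1)}z_j\mod D_j .
\]
In the limit, $\varphi(z)=\omega^{4(p-1)}z$.

The element $\omega$ is nonzero, because $\theta(\omega)=\pi$. So it is a
unit of $W(\bC_p^\flat)\supset A$, and $\rho=z\omega^{-4}$ is fixed by
$\varphi$. The fixed ring of $\varphi$ on $W(\bC_p^\flat)$ is
$W(\bF_p)=\bZ_p$. Hence $z=\rho\,\omega^4$ in $A$ with $\rho\in\bZ_p$.
Applying $\theta$ and cancelling $\pi^4$, we obtain $\tau_0(e)=\rho$.
\end{proof}

\section{Group rings}\label{sec:groups}

It remains to construct cyclotomic functionals. Let $\cO\langle G\rangle$
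be the $p$-adic completion of $\cO[G]$, so that
$\cO\langle G\rangle[1/p]=\bC_p\langle G\rangle$.

\begin{proposition}\label{prop:functional}
Let $\chi$ be as in Theorem~\ref{thm:padic}. There is a cyclotomic
functional $\tau$ on $M_n(\cO\langle G\rangle)$ with
$\tau_0(b)=\sum_g\chi(g)\,b(g)$ for every matrix $b$.
\end{proposition}

\begin{proof}
Regard $\chi$ as taking values in $A$. Let $y\in h(\Bcy G)$ be the class
whose restriction to the component of $g$ is the constant $\chi(g)$. On
that component, $\varphi(y)$ is the constant $\varphi(\chi(g))$ and
$\Delta^*\can(y)$ is the constant $\chi(g^p)$. These are equal by
hypothesis. By \eqref{eq:frob}, $y$ defines an equivariant map
$\THH(\bS[G])\to T$ that commutes with Frobenius.

We have $M_n(\cO[G])\simeq\cO\wedge\bS[G]\wedge M_n(\bS)$, and the map
from this ring to $M_n(\cO\langle G\rangle)$ is a mod $p$ equivalence. By
Section~\ref{sec:basic}, there is thus an equivalence of cyclotomic
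$T$-modules
\[
\THH(M_n(\cO\langle G\rangle))\simeq
\big(T\wedge\THH(\bS[G])\big)^\wedge_p .
\]
Define $\tau$ to be $1\wedge y$ followed by the multiplication of $T$.
This map is $T$-linear. It commutes with Frobenius because $y$ and the
multiplication do. The formula for $\tau_0$ holds on $M_n(\cO[G])$ by
construction. Both sides are additive maps from
$M_n(\cO\langle G\rangle)$ to $\cO$, hence $p$-adically continuous, so
the formula holds in general.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Combine Proposition~\ref{prop:functional} with
Theorem~\ref{thm:functional}. If $G$ has no element of order $p$, the
characteristic function of $\{1\}$ is an allowed choice of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k$ is finitely generated over $\bQ$, so that it
embeds in $\bC_p$ for every $p$. Put $\lambda=\tr_\Sigma(e)$.

Suppose that $p\in\Sigma$, or that $G$ has no element of order $p$. Then
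$g\in G_\Sigma$ if and only if $g^p\in G_\Sigma$. So
Theorem~\ref{thm:padic} applies to the characteristic function of
$G_\Sigma$, and every embedding $k\to\bC_p$ sends $\lambda$ into $\bZ_p$.
It remains only to show that $\lambda$ is rational.

The matrix $e$ has finite support. Hence
$\lambda=\tr_{\Sigma\cup\{\ell\}}(e)$ for all but finitely many primes
$\ell$. For such $\ell$, the previous paragraph shows that every
embedding $k\to\bC_\ell$ sends $\lambda$ into $\bZ_\ell$. If $\lambda$
were transcendental, some embedding would send it to an element of
absolute value greater than $1$. So $\lambda$ is algebraic, and its
minimal polynomial splits over $\bQ_\ell$ for all but finitely many
$\ell$. By the Chebotarev density theorem, $\lambda\in\bQ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kaplansky}]
Let $e\in k[G]$ be idempotent. Its coefficients generate a field that
embeds in $\bC$, so we may assume that $k=\bC$. By
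Theorem~\ref{thm:main}, $\tr(e)$ is an integer. By Kaplansky's theorem
\cite{Kaplansky,BV}, $0<\tr(e)<1$ unless $e$ is $0$ or $1$.
\end{proof}

Other choices of $\chi$ control the coefficients at nontrivial elements
of finite order.

\begin{corollary}
Let $e$ be an idempotent matrix over $\bC_p\langle G\rangle$, and let
$g\in G$ have finite order. If the centralizer of $g$ has no element of
order $p$, then $\sum_{x\sim g}e(x)\in W(\overline{\bF}_p)$.
\end{corollary}

\begin{proof}
The order of $g$ is prime to $p$. Let $r\geq1$ be minimal with $g^{p^r}$
conjugate to $g$. For $i\in\bZ/r$, let $S_i$ be the set of elements of
finite order whose prime-to-$p$ part is conjugate to $g^{p^i}$. These
sets are disjoint, and $x\in S_i$ if and only if $x^p\in S_{i+1}$. Put
$t_i=\sum_{x\in S_i}e(x)$.

Given $a\in W(\bF_{p^r})$, let $\chi$ be $\sigma^i(a)$ on $S_i$ and zero
elsewhere. Theorem~\ref{thm:padic} gives $\sum_i\sigma^i(a)t_i\in\bZ_p$.
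Let $a$ run through a $\bZ_p$-basis $a_1,\dots,a_r$. The matrix
$(\sigma^i(a_m))$ is invertible over $W(\bF_{p^r})$, since this ring is
unramified over $\bZ_p$. Hence every $t_i$ lies in $W(\bF_{p^r})$. By the
hypothesis on the centralizer, $S_0$ is the conjugacy class of $g$.
\end{proof}

\appendix
\section{On Finite Subsets of the Circle}

Tuffley showed that $X_w$ has the homotopy type of a sphere of dimension
$w$ or $w-1$ \cite{Tuffley}. We needed only the following consequence,
for which we include the standard direct argument.

\begin{lemma}\label{lem:connectivity}
The space $X_w$ is $(w-2)$-connected.
\end{lemma}

\begin{proof}
Let $X_\infty$ be the realization of the simplicial set of all nonempty
subsets of $S^1_\bullet$. An $r$-simplex has at most $r+1$ elements, so
$X_w$ contains the $(w-1)$-skeleton of $X_\infty$. It therefore suffices
to show that $X_\infty$ is contractible. It is connected, since it has a
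single vertex $*$.

Let $X'\subset X_\infty$ consist of the subsets containing the basepoint.
Under union, $X'$ is a connected topological monoid in which every
element is idempotent. So each $\alpha\in\pi_iX'$ with $i\geq1$ satisfies
$\alpha=\alpha+\alpha$, and $X'$ is contractible. For
$\alpha\in\pi_iX_\infty$, the union map gives
\[
\alpha=\alpha\cup\alpha=(\alpha\cup *)+(*\cup\alpha).
\]
Both terms come from $\pi_iX'$, so $\alpha=0$.
\end{proof}

\end{document}
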